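\documentclass[11pt]{amsart}

\usepackage{lmodern}
\usepackage{microtype}
\usepackage[english]{babel}
\usepackage{mathtools,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\DeclareMathOperator{\mre}{Re}
\DeclareMathOperator{\mim}{Im}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\UH}{\mathbb{H}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}

\title[The Hummel--Scheinberg--Zalcman conjecture]{The Hummel--Scheinberg--Zalcman conjecture for $H^p$ with large $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that there is a $p_0<\infty$ such that, for every $p\geq p_0$ and every $n\geq1$, the $n$th Taylor coefficient of a zero-free function in the unit ball of $H^p$ has modulus at most $(2/e)^{1-1/p}$. We also find the extremal functions. This confirms the Hummel--Scheinberg--Zalcman conjecture in that range of exponents. The proof rests on a sharp pointwise majorant for the Poisson integral of $\mre (z^{-n}f)$, and on a maximum principle that carries this information from $p=\infty$ to finite $p$ without loss.
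\end{abstract}

\maketitle

\section{Introduction}
Let $H^p$ be the Hardy space of the unit disc $\D$, with norm $\|\cdot\|_p$ taken with respect to the rotation invariant probability measure $m$ on the circle $\T$, and write $f(z)=\sum_{k\geq0}a_kz^k$. For $p\geq1$, the bound $|a_n|\leq\|f\|_p$ is attained by $z^n$. Hummel, Scheinberg, and Zalcman~\cite{HSZ} conjectured in 1977 that for functions without zeros the best constant is $(2/e)^{1-1/p}$, for all $n\geq1$ and $1<p<\infty$. We prove this for all large $p$.

\begin{theorem}\label{thm:main}
There is an absolute constant $p_0$ with the following property. If $p_0\leq p<\infty$ and $n\geq1$, then
\begin{equation}\label{eq:main}
|a_n|\leq\left(\frac2e\right)^{1-1/p}\|f\|_p
\end{equation}
for every $f$ in $H^p$ that has no zeros in $\D$. Equality holds precisely when
\begin{equation}\label{eq:ext}
f(z)=C\,(1+\zeta z^n)^{2/p}\exp\left(\Big(1-\frac1p\Big)\frac{\zeta z^n-1}{\zeta z^n+1}\right)
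\end{equation}
with $C\neq0$ and $|\zeta|=1$.
\end{theorem}

The essential point is that $p_0$ does not depend on $n$. This falls short of the full conjecture: our proof gives no numerical value for $p_0$, and it says nothing about the sharp constant for $1<p<p_0$.

The cases $n=1$ and $n=2$ of the conjecture are due to Brown~\cite{Brown} and Suffridge~\cite{Suffridge}. The limiting case $p=\infty$ is Krzy\.z's conjecture~\cite{Krzyz}. It was verified for $n\leq5$ in a series of papers ending with~\cite{Samaris} (see~\cite{MSUV} for the history), and recently for $n=6$ and $n=7$ by Wikstr\"om~\cite{Wikstrom} and Xie~\cite{Xie}. Horowitz~\cite{Horowitz} and Ermers~\cite{Ermers} obtained the bounds $0.99987\ldots$ and $0.9991\ldots$ for all $n$. Agler and McCarthy~\cite{AM} showed that, if an extremal function for $p=\infty$ has $n$ singularities on $\T$, then the problem reduces to an entropy inequality, since proved by Lei and Zhang~\cite{LZ}. The difficulty is thus to deal with extremal functions that have fewer singularities. Krushkal has announced proofs of both conjectures (see~\cite{Krushkal}), but the recent papers just cited treat even the case $p=\infty$ as open, and we make no use of his work.

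Our starting point is the paper of Brevig, G\'omez-Serrano, Ortega-Cerd\`a, and Seip~\cite{BGOS}. They extend a sharp Hardy space inequality to all real $p\geq2$ by using potential theory to give the defect a sign, and they identify the extremals by taking real powers of zero-free functions. We use the same two devices, although none of their results.

Here is the plan. Let $\UH$ be the upper half-plane and put $z=e^{is}$. Given $n\geq1$ and a bounded analytic function $f$, set
\begin{equation}\label{eq:psiU}
\psi\coloneqq z^{-n}f(z),\qquad
\U\coloneqq\sum_{k=1}^n\big(\overline{a_{n-k}}\,z^k-a_{n-k}\,z^{-k}\big),\qquad
h\coloneqq\mre(\psi+\U).
\end{equation}
We regard these as functions of $z$ or of $s$, as convenient. Since $\U$ is imaginary on $\T$, the function $h$ is the Poisson integral of $\mre\psi$, and $h=\mre a_n$ at $z=0$. If $0<|f|\leq1$ in $\D$, then we write $\psi=-e^{i\Phi}$ and call the analytic function $\Phi$ on $\UH$ a \emph{phase} of $f$. It maps $\{\mim\Phi<0\}$ conformally onto the lower half-plane (Lemma~\ref{lem:face}).

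The model case is $n=1$ and $f(z)=-\exp\big(\frac{z+1}{z-1}\big)$, for which we attach a star to each object. Thus
\[\Phi_*(s)=-s-\cot\frac s2\qquad\text{and}\qquad\U_*(s)=-\frac{2i}{e}\sin s.\]
The relation $\Gamma\circ\Phi_*=h_*$ on $\{\mim\Phi_*<0\}$ defines a bounded $2\pi$-periodic harmonic function $\Gamma$ in the lower half-plane, and $\Gamma(-i\infty)=2/e$.

\begin{theorem}\label{thm:point}
If $0<|f|\leq1$ in $\D$ and $n\geq1$, then $h\leq\Gamma\circ\Phi$ in $\{\mim\Phi<0\}$.
\end{theorem}

The value at $z=0$ is Krzy\.z's bound, but Theorem~\ref{thm:main} needs the estimate at every point. When $p$ is large, Theorem~\ref{thm:point} applies to an extremal function for \eqref{eq:main} with a small error. Where the estimate is far from an equality, this error does no harm. Where it is close to an equality, we show that the extremal function locally resembles the model, and there the exact defect turns out to be subharmonic. The maximum principle joins the two regimes.

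\subsection*{Organization}
Theorem~\ref{thm:point} is proved in Section~\ref{sec:point}, apart from an inequality for harmonic measure that occupies Section~\ref{sec:interval}. Section~\ref{sec:main} contains the proof of Theorem~\ref{thm:main}, and Section~\ref{sec:appl} treats the polydisc.

\subsection*{AI disclosure}
This paper was written by an AI system. The numerical inequalities in Section~\ref{sec:interval} involve only values of elementary functions and were obtained without software.

\section{Proof of Theorem~\ref{thm:point}}\label{sec:point}

\begin{lemma}\label{lem:face}
If $0<|f|\leq1$, then $\Phi$ maps $\{\mim\Phi<0\}$ conformally onto the lower half-plane.
\end{lemma}

\begin{proof}
Since $|z|^n\leq|z^n/f|$, the function $z^n/f$ is a proper map from $G=\{|z^n/f|<1\}$ to $\D$. Its only zero is the origin, so $G$ is connected, and $G$ is simply connected by the maximum principle. Hence $z^n/f$ is the $n$th power of a conformal map of $G$ onto $\D$. Take logarithms.
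\end{proof}

We denote the inverse map by $\sigma$. Let $\mathcal F_N$ be the class of singular inner functions with at most $N$ atoms, unimodular constant factors being allowed. Their phases are the functions
\begin{equation}\label{eq:phase}
\Phi(s)=c-ns-\sum_{j=1}^N\lambda_j\cot\frac{s-t_j}{2},\qquad c,t_j\in\R,\quad\lambda_j\geq0.
\end{equation}
For a bounded interval $J=(a,b)$ and $y$ in $J$, let
\begin{equation}\label{eq:omega}
\omega_J\varphi(y)\coloneqq\frac1\pi\int_{\R\setminus J}\sqrt{\frac{(y-a)(b-y)}{(t-a)(t-b)}}\,\frac{\varphi(t)}{|t-y|}\,dt.
\end{equation}
This is the integral of $\varphi$ against harmonic measure at $y$ for the domain $\C\setminus(\R\setminus J)$; see~\cite{BGR}. The decomposition in the next lemma is of the kind used by Eremenko and Gabrielov~\cite{EG} for rational functions with real critical points.

\begin{lemma}\label{lem:windows}
Suppose that \eqref{eq:phase} has no critical points in $\UH$. Then $\sigma$ extends continuously to $\R$, and $E\coloneqq\{x\in\R:\sigma(x)\in\R\}$ is closed, nonempty, and $2\pi n$-periodic. Across each component $J$ of $\R\setminus E$, the map $\sigma$ continues to an analytic map $\sigma_J\colon\UH\to\UH$, continuous up to $\R$ and real on $\R\setminus J$. The boundary function $H\coloneqq h\circ\sigma$ satisfies
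\begin{equation}\label{eq:H}
H=-\cos\ \text{ on }E\qquad\text{and}\qquad H=\tfrac12\,\omega_J(H-\cos)\ \text{ on }J.
\end{equation}
\end{lemma}

\begin{proof}
The function $\Phi+ns$ is bounded outside a union of small disjoint discs around the poles, so $\Phi$ has no finite asymptotic values. Its critical values are real. Hence every branch of $\Phi^{-1}$ extends to the open upper or lower half-plane in which it starts. It is continuous up to $\R$, because its cluster set at a real point $x$ is a connected subset of $\Phi^{-1}(x)\cup\{\infty\}$ and cannot be $\{\infty\}$. It omits $\R$, where $\Phi$ is real or infinite. This gives $\sigma_J$. If $E$ were empty, then $\sigma$ would be an entire function with values in $\UH$.

Suppose that $x$ is real and $\sigma_J(x)$ is in $\UH$. Then $\sigma_J$ continues across $x$ to the lower half-plane, and the continuation is $\sigma$ by Lemma~\ref{lem:face}. So a circle that crosses $\R$ at $x$ and at another point of $J$ is the injective image under $\Phi$ of a Jordan curve in $\UH$. By the argument principle, $\Phi$ maps the interior of that curve conformally onto the disc. Thus $\sigma$ maps the segment between the two points into $\UH$, and $x$ is in $J$.

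At real points other than poles we have $h=-\cos\Phi$, which gives the first identity in \eqref{eq:H}. The function $\frac12\big(h(\sigma(\overline\zeta))+h(\sigma_J(\zeta))\big)$ on $\UH$ has vanishing normal derivative on $J$. Its even extension is bounded and harmonic in $\C\setminus(\R\setminus J)$, which gives the second.
\end{proof}

Let us apply this to the model. Set
\[W_*(s)\coloneqq\frac2e(1-\cos s)\qquad\text{and}\qquad R\coloneqq\frac\pi2+1.\]
We have $\Phi_*'=\cos s/(1-\cos s)$, so all critical points are real and
\begin{equation}\label{eq:model}
\U_*'=-iW_*\Phi_*'.
\end{equation}
The set $E$ is the image of the intervals where $\Phi_*'\leq0$. It equals $E_*\coloneqq[R,2\pi-R]+2\pi\Z$, and we call its components \emph{walls}. Write $J_*\coloneqq(-R,R)$, and let $\sigma_-$ and $\sigma_+$ stand for $\sigma$ and $\sigma_{J_*}$ in the model. The arc $\sigma_-(J_*)$ joins $\pi/2$ to $-\pi/2$. It stays in the strip $|\mre s|<\pi/2$, since $\mim\Phi_*(\pm\pi/2+iy)=\tanh y-y<0$. The range of $\sigma_+$ is the bounded region below this arc.

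Define $\Psi\coloneqq\mre\U_*\circ\sigma_\pm$ in the upper and lower half-planes, respectively. Note that $\mre\U_*(s)=\frac2e\cos(\mre s)\sinh(\mim s)$. Hence $\Psi$ is positive and bounded in $\UH$. Its boundary function $u$ from below is periodic, nonnegative, and zero on $E_*$, and its boundary function from above is $u_0\coloneqq u\mathbf 1_{J_*}$. In the lower half-plane,
\begin{equation}\label{eq:GammaPsi}
\Gamma(\zeta)=\Psi(\zeta)-\mre e^{i\zeta},
\end{equation}
so that $\Gamma=u-\cos$ on $\R$.

\begin{lemma}\label{lem:super}
Let $I\coloneqq(R-2\pi,2\pi-R)$. Then $\Psi$ is superharmonic in $\C\setminus(\R\setminus I)$.
\end{lemma}

\begin{proof}
The function $\Psi$ is continuous across $I$ and harmonic across $J_*$. By \eqref{eq:model}, its derivative in the vertical direction is $\mre W_*\circ\sigma_\pm$. On $I\setminus J_*$, both $\sigma_+$ and $\sigma_-$ are real and $\cos\sigma_+\geq0\geq\cos\sigma_-$. So the derivative from above is at most the derivative from below.
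\end{proof}

We postpone the proof of the following inequality to Section~\ref{sec:interval}.

\begin{lemma}\label{lem:interval}
The function $\Gamma$ is positive. If $\rho\coloneqq\frac12(\Gamma-\cos)$, then $\omega_J\rho\leq\Gamma$ on $J$ for every bounded interval $J$.
\end{lemma}

Critical points will be removed by a form of Schiffer's interior variation~\cite{Schiffer}.

\begin{lemma}\label{lem:schiffer}
Fix $n$, $N$, and $\psi_0$ with $|\psi_0|>1$. Suppose that $(f,z_0)$ maximizes $h(z_0)$ among the pairs with $f$ in $\mathcal F_N$ and $\psi(z_0)=\psi_0$. Then $\Phi$ has no critical points in $\UH$.
\end{lemma}

\begin{proof}
We work in the disc. Suppose that $z_1\neq0$ is a critical point. Then $z_1\neq z_0$ by Lemma~\ref{lem:face}. Choose a local coordinate $w$ at $z_1$ such that $\Phi=\Phi(z_1)+w^\nu$ with $\nu\geq2$, and expand the bounded analytic function $\cH\coloneqq\psi+\U$ as $\sum c_jw^j$.

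We claim that $c_k\neq0$ for some $k$ not divisible by $\nu$. Otherwise, the rotation $w\mapsto e^{2\pi i/\nu}w$ defines a local map $\varsigma(z)$ that fixes $z_1$ and preserves $\psi$ and $\U$. Since $\U$ is rational and nonconstant, $\varsigma$ is algebraic. Writing $f=e^g$ with $g$ rational, we get $(\varsigma/z)^n=\exp(g\circ\varsigma-g)$. On a compact Riemann surface, the exponential of a nonconstant meromorphic function is not meromorphic. Hence $\varsigma/z$ is constant and $\varsigma(z)=z$, which is false. Let $k$ be the least such index.

Let $\Delta=\{|w|<r\}$ be small. For small complex $\varepsilon$, put $\kappa_\varepsilon(v)\coloneqq v(1-\varepsilon/v)^{1/\nu}$. Choose a diffeomorphism $v=v_\varepsilon(w)$ on $\Delta$ that equals $\kappa_\varepsilon^{-1}$ near $\partial\Delta$ and tends to the identity in $C^1$ as $\varepsilon\to0$. Replace $\Phi$ in $\Delta$ by $\Phi(z_1)+v^{\nu-1}(v-\varepsilon)$. This changes nothing near $\partial\Delta$, and turns $\psi$ into a function $\psi_\varepsilon$. By the measurable Riemann mapping theorem~\cite{AB}, there is a quasiconformal self-map $\phi_\varepsilon$ of $\D$ that is conformal outside $\Delta$, is an analytic function of $v$ in $\Delta$, and satisfies $\phi_\varepsilon(z_0)=0$ and $\phi_\varepsilon(1)=1$. It tends to a M\"obius map as $\varepsilon\to0$.

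The function $\psi_\varepsilon\circ\phi_\varepsilon^{-1}$ is meromorphic and zero-free, with a single pole of order $n$. Its modulus has upper limit at most $1$ on $\T$, and it is analytic and unimodular there except at no more than $N$ points. After an automorphism of $\D$ that moves the pole to the origin, it therefore gives a competing pair. The new value is
\[\mre\frac{1}{2\pi i}\int_\T\cH\,\frac{d\phi_\varepsilon}{\phi_\varepsilon}=h(z_0)+\mre\frac1{2\pi i}\int_{\partial\Delta}\cH\,\frac{d\phi_\varepsilon}{\phi_\varepsilon}.\]
We compute the last integral in the variable $v$, where $w=\kappa_\varepsilon(v)$. The function $\log\phi_\varepsilon$ is analytic in $v$, and its derivative at $0$ tends to some $\gamma\neq0$. The terms $c_jw^j$ with $\nu\mid j$ are polynomials in $v$ and contribute nothing. For the remaining terms we shrink the contour to $|v|=2|\varepsilon|$, and find that
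\[\frac1{2\pi i}\int_{\partial\Delta}\cH\,\frac{d\phi_\varepsilon}{\phi_\varepsilon}=c_k\gamma\binom{k/\nu}{k+1}(-\varepsilon)^{k+1}+o(|\varepsilon|^{k+1}).\]
The binomial coefficient is not zero, so a suitable $\varepsilon$ increases the value.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:point}]
By \eqref{eq:psiU}, both sides of the inequality are continuous under locally uniform convergence of $f$. If it fails, then it therefore fails for some $f$ in some $\mathcal F_N$, at a point $z_0$. Put $\psi_0=\psi(z_0)$, which determines $\Gamma(\Phi(z_0))$, and consider the extremal problem of Lemma~\ref{lem:schiffer}. We have $|z_0|^n\leq1/|\psi_0|$ for all competitors. A maximizing sequence cannot have $f\to0$, since then $h(z_0)\to0$ while $\Gamma>0$. So a maximizer exists, and it violates the inequality.

By Lemma~\ref{lem:schiffer}, we may apply Lemma~\ref{lem:windows} to it. Let $\delta$ be the maximum of $H-\Gamma$ on $\R$. On $E$ we have $H=-\cos\leq\Gamma$. On a complementary interval $J$, Lemma~\ref{lem:interval} gives
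\[H=\tfrac12\,\omega_J(H-\cos)\leq\omega_J\rho+\delta/2\leq\Gamma+\delta/2.\]
Hence $\delta\leq0$. Then $h\circ\sigma\leq\Gamma$ in the lower half-plane, a contradiction.
\end{proof}

\section{Proof of Lemma~\ref{lem:interval}}\label{sec:interval}
Intervals that meet only one component of $\R\setminus E_*$ are handled by Lemma~\ref{lem:super}. The others require some estimates. Let
\[\Lambda\varphi(x)\coloneqq\frac1\pi\,\mathrm{p.v.}\!\int_\R\frac{\varphi(x)-\varphi(t)}{(x-t)^2}\,dt\]
be the outward normal derivative of the Poisson extension of $\varphi$, and put $q\coloneqq-\Lambda\rho$. The functions $\Gamma$, $\rho$, and $q$ are even and $2\pi$-periodic, and $q$ has mean zero.

\begin{lemma}\label{lem:data}\leavevmode
\begin{enumerate}
\item[(a)] We have $q\leq-1/e$ on $E_*$, and $\frac12\cos\leq q\leq\frac12\cos+0.053$ on $J_*$.
\item[(b)] We have $\Gamma\geq0.588$.
\item[(c)] We have $\rho(x)=1/e+\sum_{k\geq1}\rho_k\cos kx$, where $\rho_1=-(1+e^{-2})/2$, $\rho_2>0$,
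\[\sum_{k\geq3}\frac{|\rho_k|}{\sqrt k}<0.032,\qquad\text{and}\qquad\sum_{k\geq2}\frac{|\rho_k|}{\sqrt k}<0.055.\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:model} and \eqref{eq:GammaPsi},
\[\Lambda\Gamma=\mre W_*\circ\sigma_-+\cos,\qquad q=-\tfrac12\mre W_*\circ\sigma_-,\qquad\Lambda u_0=-\mre W_*\circ\sigma_+.\]
The second formula gives $q\leq-1/e$ on $E_*$ and $q(R)=-1/e$. On $J_*$, where $\sigma_+=\sigma_-$, we get $q=\frac12\cos+\frac14g$ and $\Lambda\Gamma=-\frac12g$, with
\[g(x)\coloneqq\Lambda u_0(x)-\Lambda u(x)=\frac1\pi\int_{\R\setminus J_*}\frac{u(t)}{(x-t)^2}\,dt.\]
This function is positive, even, and convex, so $g\leq g(R)=2\sin1-4/e<0.212$. This proves (a), and shows that $\Lambda\Gamma\geq-0.106$ on $\overline{J_*}$.

The same bound holds on $E_*$. Indeed, for $\pi/2\leq s\leq\pi$ we have $|\Phi_*'|\leq1/2$, and so $|\sin\Phi_*(s)|\leq(\pi-s)/2\leq\frac\pi4\sin s$. Hence $W_*(s)+\cos\Phi_*(s)$ increases on this interval. It follows that
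\[\Gamma(x)-\frac2e=-\frac1\pi\int_{-\pi}^\pi\log\Big|2\sin\frac{x-t}2\Big|\,\big(\Lambda\Gamma(t)+0.106\big)\,dt\geq-0.212\log2,\]
which proves (b).

For (c), put $S(z)=\exp\big(\frac{z+1}{z-1}\big)$ and $\omega=e^{-i\zeta}$. Then $\Gamma(\zeta)$ is the real part of $(1/z-z)/e-1/\omega$, where $z=\omega S(z)$. Fix $k\geq1$, and let $c_j$ be the Taylor coefficients of $S^k$. They satisfy $c_0=e^{-k}$ and
\[(j+1)c_{j+1}=2(j-k)c_j-(j-1)c_{j-1}.\]
By Lagrange inversion, the coefficient of $\cos kx$ in $\Gamma$ is
\[-\frac{c_{k+1}+c_{k-1}}{ek}=-\frac{2c_{k-1}}{ek(k+1)}.\]
This gives $\rho_1$, together with $\rho_2=\frac23e^{-3}$, $\rho_3=-e^{-4}$, $\rho_4=\frac{22}{15}e^{-5}$, and $\rho_5=-\frac{17}9e^{-6}$. Since $c_{k+1}=-\frac{k-1}{k+1}c_{k-1}$ and $c_{k-1}^2+c_{k+1}^2\leq1$, we also have $|\rho_k|\leq0.261/k^2$ for $k\geq2$. It remains to use that $\sum_{k\geq6}k^{-5/2}\leq\frac23(5.5)^{-3/2}$.
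\end{proof}

Write $\rho_0\coloneqq\rho-1/e$. For $\tau>0$ and $L>0$, define
\begin{align*}
\ell(\tau,b)&\coloneqq\frac1{\sqrt\pi}\int_0^\infty\rho_0(b+t)\,e^{-\tau t}\,\frac{dt}{\sqrt t}=\sum_{k\geq1}\rho_k\mre\frac{e^{ikb}}{\sqrt{\tau-ik}},\\
\lambda_L(b)&\coloneqq\frac1{\sqrt\pi}\int_0^\infty\frac{\rho_0(b+t)}{(1+t/L)^{3/2}}\,\frac{dt}{\sqrt t}.
\end{align*}
Then $\lambda_L(b)$ is the average of $\ell(\tau,b)$ against a gamma distribution for which $\tau$ has mean $3/(2L)$ and second moment $15/(4L^2)$.

\begin{lemma}\label{lem:ell}
We have $\ell(\tau,b)\leq\mu(b)$, where $\mu$ is the $2\pi$-periodic function that equals $0.13$ on $[-1.7,0]$, equals $0.312$ on $(0,1.25]$, and equals $0.624$ on the rest of the period. Moreover,
\begin{equation}\label{eq:lower}
\lambda_L(R)\geq0.522+\frac{0.09}L-\frac{0.8}{L^2}\ \text{ for all }L,\qquad\lambda_L(R)\geq0.257\ \text{ for }L\geq0.87.
\end{equation}
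\end{lemma}

\begin{proof}
The argument of $(\tau-ik)^{-1/2}$ lies in $[0,\pi/4]$, and its modulus is at most $k^{-1/2}$. So the first assertion follows from Lemma~\ref{lem:data}~(c), since $-\cos$ is at most $0.129$ on $[-1.7,\pi/4]$ and at most $0.449$ on $[-1.7,1.25+\pi/4]$.

For $b=R$ the term $k=2$ is positive. With $\alpha=1-\pi/4$, we therefore have
\[\ell(\tau,R)\geq|\rho_1|\mre\big(e^{i\alpha}(1+i\tau)^{-1/2}\big)-0.032.\]
By Taylor's formula, the real part is at least $\cos\alpha+\frac12\tau\sin\alpha-\frac38\tau^2$. Averaging gives the first bound in \eqref{eq:lower}. The real part is also at least $(1+\tau)^{-1/2}\sin1$, and Jensen's inequality gives the second.
\end{proof}

Now let $J=(a,b)$ and $L=b-a$, and put
\[X(x)\coloneqq\frac1{x-a}-\frac1L\qquad\text{and}\qquad K(a,b)\coloneqq\int_a^bq(x)\sqrt{X(x)}\,dx.\]
Green's formula for the slit plane reads (see~\cite{BGR})
\[\omega_J\rho(y)-\rho(y)=\frac1\pi\int_a^b\log\frac{\sqrt{X(x)}+\sqrt{X(y)}}{|\sqrt{X(x)}-\sqrt{X(y)}|}\,q(x)\,dx.\]
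Differentiation gives the Hadamard formulas
\begin{equation}\label{eq:hadamard}
\partial_a\,\omega_J\rho(y)=-\frac{\sqrt{X(y)}}{\pi}K(a,b),\qquad
\partial_b\,\omega_J\rho(y)=\frac{2}{\pi\sqrt{X(y)}}\,\partial_bK(a,b).
\end{equation}

\begin{lemma}\label{lem:edge}
If $1.7\leq a\leq R$ and $b>a$, then $K(a,b)<0$.
\end{lemma}

\begin{proof}
Put $w(x)=(x-a)^{-1/2}$. Since $\sqrt X/w$ decreases, it suffices to show that $\int_a^xqw<0$ for every $x>a$. Let $x_1=2\pi-R$ and $c=-\frac12\cos a-0.053>0$. By Lemma~\ref{lem:data}~(a), we have $q\leq-c$ on $[a,x_1]$, so we may assume that $x>x_1$.

The same lemma shows that the odd periodic function $\int_0^xq$ is nonnegative on $[0,\pi]$ and attains its maximum in $[\pi/2,1.7]$. Hence $\int_a^yq\leq\frac12(1-\sin a)$ for every $y$. Splitting $w$ into $(w-w(x_1))_+$ and the decreasing function $\min(w,w(x_1))$, we obtain
\[\sqrt{x_1-a}\int_a^xqw\leq-c\,(x_1-a)+\tfrac12(1-\sin a)\leq-c\,(\pi-2)+\tfrac12(1-\sin a).\]
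The right-hand side is convex in $a$, and it is negative at $a=1.7$ and at $a=R$.
\end{proof}

\begin{lemma}\label{lem:record}
If $R-2\pi\leq a\leq1.7$ and $b\geq2\pi-1.7$, then $K(a,b)<K(a,R)$.
\end{lemma}

\begin{proof}
Put $l=R-a$, and let $y\to a$ in $(\omega_{(a,b)}\rho(y)-\omega_{(a,R)}\rho(y))/\sqrt{y-a}$. By \eqref{eq:hadamard}, the limit is $\frac2\pi(K(a,b)-K(a,R))$. We can also compute it from \eqref{eq:omega}, with $\rho_0$ in place of $\rho$. For the integrals over $(-\infty,a)$ we use that
\[\partial_L\sqrt{\frac{L-d}{L+t}}=\frac{d+t}{2\sqrt{L-d}\,(L+t)^{3/2}},\qquad d=y-a.\]
The result is
\begin{align*}
\frac2{\sqrt\pi}\big(K(a,b)-K(a,R)\big)&=\frac{\lambda_L(b)}L-\frac{\lambda_l(R)}l+\int_l^L\frac{\lambda_r(-a)}{2r^2}\,dr\\
&\leq\frac{\mu(b)-\mu_0/2}{L}-\frac{\lambda_l(R)-\mu_0/2}{l}
\end{align*}
for any $\mu_0\geq\mu(-a)$. Note that $L\geq l+2.01$, and that either $\mu(b)\leq0.312$ or $L\geq l+4.96$.

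If $a\geq0$, then $0.87\leq l\leq R$ and we take $\mu_0=0.13$. It suffices that $\lambda_l(R)$ exceeds
\[0.065+\max\Big(\frac{0.247\,l}{l+2.01},\frac{0.559\,l}{l+4.96}\Big).\]
This is less than $0.256$, so \eqref{eq:lower} applies.

If $a<0$, then $R<l\leq2\pi$ and we take $\mu_0=0.624$. It suffices that
\[\lambda_l(R)>0.312\Big(1+\frac l{l+4.96}\Big).\]
The right-hand side increases with $l$, and at $l=3,4,2\pi$ it is less than $0.430$, $0.452$, $0.487$. The first bound in \eqref{eq:lower} also increases on $[R,2\pi]$, and at $L=R,3,4$ it exceeds $0.435$, $0.463$, $0.494$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:interval}]
Positivity is Lemma~\ref{lem:data}~(b). Suppose that $\omega_J\rho(y)>\Gamma(y)$. We replace $J$ by a subinterval $(a,b)$ that maximizes $\omega_{(a,b)}\rho(y)$. This quantity tends to $\rho(y)\leq\Gamma(y)$ when an endpoint tends to $y$, so $a<y<b$. By \eqref{eq:hadamard}, $K(a,b)\geq0$, and by symmetry $K(-b,-a)\geq0$.

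Put $\Xi(\zeta)=\Psi(\zeta)-\mre e^{i\zeta}$. The bounded function $\frac12(\Xi(\zeta)+\Xi(\overline\zeta))$ is superharmonic off $\R\setminus I$ by Lemma~\ref{lem:super}. On $\R$ it equals $\frac12(u+u_0)-\cos\geq\rho$, and on $I$ it equals $\Gamma$. So $J$ is not contained in $I$, nor in a translate of $I$ by a multiple of $2\pi$. Hence $J$ contains a wall. After translating and reflecting, we may assume that among the walls in $J$, one nearest to $y$ is $[R,2\pi-R]$, and that $y\leq\pi$. By Lemma~\ref{lem:edge}, $a<1.7$ and $b>2\pi-1.7$.

We need one more estimate. Put $d_1=y-a$ and $d_2=b-y$. The function $t\mapsto(1+t/L)^{-1/2}(1+t/d_2)^{-1}$ is the Laplace transform of a probability measure. So the half-line $(b,\infty)$ contributes at most $\mu(b)\sqrt{d_1/(\pi Ld_2)}$ to $\omega_J\rho_0(y)$, and similarly for $(-\infty,a)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:crude}
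\omega_J\rho(y)\leq\frac1e+\frac1{\sqrt\pi}\Big(\frac{\mu(-a)^2}{d_1}+\frac{\mu(b)^2}{d_2}\Big)^{1/2}.
\end{equation}

Suppose first that $R\leq y\leq\pi$. Then $1/d_1+1/d_2\leq1.65$, and \eqref{eq:crude} is less than $0.821$. But $\Gamma(y)=-\cos y\geq\sin1>0.841$.

Suppose next that $y<R$ and $a<R-2\pi$. Then $J$ contains the wall $[R-2\pi,-R]$ as well. So $y\geq0$, and $a<1.7-2\pi$ by Lemma~\ref{lem:edge}. The definition of $\mu$ now shows that $\mu(b)^2/d_2\leq0.624^2/4.96$ and $\mu(-a)^2/d_1\leq0.624^2/7.53$. Hence \eqref{eq:crude} is less than $0.572$, contrary to Lemma~\ref{lem:data}~(b).

Suppose finally that $y<R$ and $a\geq R-2\pi$. Let $b'$ maximize $K(a,\cdot)$ on $[R,b]$. By Lemma~\ref{lem:record}, $K(a,b')>K(a,b)$. The factor $X(y)^{-1/2}$ in \eqref{eq:hadamard} is positive and decreases with the right endpoint. Integration by parts over $[b',b]$ therefore gives $\omega_{(a,b)}\rho(y)<\omega_{(a,b')}\rho(y)$, contrary to the choice of $(a,b)$.
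\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}
Set $\theta\coloneqq1/p$. By Montel's and Hurwitz's theorems, there is a zero-free $f$ with $\|f\|_p=1$ that maximizes $|a_n|$. Fix any such $f$, normalized by $a_n=A>0$. The functions \eqref{eq:ext} give equality in \eqref{eq:main}, so
\begin{equation}\label{eq:A}
(2/e)^{1-\theta}\leq A\leq1.
\end{equation}
Throughout this section, $o(1)$ refers to $\theta\to0$ and is uniform in $n$ and $f$. The letters $c$ and $C$ denote positive absolute constants, and primes denote derivatives with respect to $s$. We keep the notation \eqref{eq:psiU}, and define
\[\xi\coloneqq\log(-\psi),\qquad P\coloneqq A+2\sum_{k=1}^n\overline{a_{n-k}}\,z^k,\qquad W\coloneqq P-\U.\]
The Laurent polynomial $W$ equals $\mre P$ on $\T$, and $\psi-W=O(z)$ at the origin. The first assertion of the next lemma is the standard variational condition (compare~\cite{HSZ,MSUV}).

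\begin{lemma}\label{lem:EL}
We have $W=A|f|^p$ on $\T$. In particular, $f$ is bounded and $\mre P>0$ in $\D$. Moreover,
\begin{equation}\label{eq:ode}
W\xi'=W'-(1-\theta)P'=\theta P'-\U'.
\end{equation}
\end{lemma}

\begin{proof}
Varying $f$ to $fe^{\varepsilon z^k}$ with complex $\varepsilon$, we get $a_{n-k}=A\int_\T|f|^pz^k\,dm$ for $k\geq0$, where $a_j=0$ for $j<0$. This is the first assertion. By the Fej\'er--Riesz theorem, $f=SQ^{2\theta}$, where $Q$ is a polynomial without zeros in $\D$, $A|Q|^2=W$ on $\T$, and $S$ is a singular inner function. Varying $f$ to $fS^\varepsilon$ with real $\varepsilon$, we see that $W$ has integral zero against the singular measure of $S$. So this measure is carried by the zeros of $W$.

It follows that $W\xi'$ is a Laurent polynomial. Since
\[W'-W\xi'=(W-\psi)'-(W-\psi)\xi'=O(z),\]
the left-hand side is a polynomial in $z$ that vanishes at the origin. On $\T$ we have $\mre\xi=\theta\log(W/A)$, so the real part of this polynomial is $(1-\theta)W'$ there. Hence it equals $(1-\theta)P'$.
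\end{proof}

Put $\beta\coloneqq\log\|f\|_\infty\geq0$. A phase of $e^{-\beta}f$ is $-i(\xi-\beta)$. By Lemma~\ref{lem:face}, $\xi$ is a conformal coordinate on $\Omega\coloneqq\{\mre\xi>\beta\}$, with range a half-plane. By Theorem~\ref{thm:point},
\begin{equation}\label{eq:d}
d\coloneqq e^\beta\,\Gamma\big(-i(\xi-\beta)\big)-h\geq0\qquad\text{in }\Omega.
\end{equation}
The harmonic function $\beta+n\mim s-\mre\xi$ is nonnegative, so its quotient by $\mim s$ decreases along vertical lines. In other words,
\begin{equation}\label{eq:mono}
(\mre\xi-\beta)/\mim s\ \text{ is nondecreasing in }\mim s.
\end{equation}

\begin{lemma}\label{lem:bounds}
We have $\beta=o(1)$. For small $\theta$, the function $\cH\coloneqq\psi+\U-\theta P$ satisfies $|\mre\cH|\leq3$ in $\UH$, and $|\psi-W|\leq2$ in $\M\coloneqq\{\mre\xi\geq3\}$.
\end{lemma}

\begin{proof}
Let $M=Ae^{p\beta}$ be the maximum of $W$ on $\R$, attained at $s_1$. By Hopf's lemma, the upward derivative of $\mre P$ at $s_1$ is negative. So \eqref{eq:ode} shows that the upward derivative of $\mre\xi$ is positive. Hence the ray $\xi=\xi(s_1)+t$, $t>0$, corresponds to a curve in $\Omega$ that starts at $s_1$. By \eqref{eq:ode}, we have $(W/\psi)'=(1-\theta)P'/\psi$. Integrating along the curve and using that $W/\psi\to1$, we obtain
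\[\psi(s_1)-M=(1-\theta)\Big(\int_0^\infty e^{-t}P\,dt-P(s_1)\Big).\]
Taking real parts gives $\theta M\leq e^\beta$. Thus $e^{(p-1)\beta}\leq p/A$, and $\beta=o(1)$.

On $\R$ we have $|\mre\cH|=|\mre\psi-\theta W|\leq2e^\beta$, and $\cH$ is bounded, which gives the second assertion. By \eqref{eq:ode}, $d\cH/d\xi=\psi-W$ in $\Omega$. The last assertion is now the gradient estimate for a bounded harmonic function in a disc of radius $2$.
\end{proof}

By \eqref{eq:mono}, $\M$ is the region above a continuous graph over $\R$. On $\M$, the quotient $\chi\coloneqq W/\psi$ satisfies $|\chi-1|\leq2/|\psi|<1/2$. Put $\kappa\coloneqq\theta/(1-\theta)$. We define a corrected phase and the corresponding defect on $\M$ by
\[i\Phi\coloneqq\xi+\kappa\log A-\kappa\log\chi\qquad\text{and}\qquad v\coloneqq A^\kappa\mre\U-\Psi\circ\Phi.\]
The reason for this choice is that
\[\mim\Phi=-\log|\psi|-\kappa\log A+\kappa\log|W/\psi|\]
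vanishes on $\R$, and that \eqref{eq:ode} turns into the equation \eqref{eq:model} of the model:
\begin{equation}\label{eq:Phi}
\U'=-iW\Phi'.
\end{equation}
However, $\Phi$ is singular at the zeros of $W$ in $\UH$, so we can only continue it below $\M$ in certain places. By \eqref{eq:GammaPsi},
\begin{equation}\label{eq:v}
v=A^\kappa h+A^\kappa\mre\big(\psi(\chi^{-\kappa}-1)\big)-\Gamma\circ\Phi.
\end{equation}
Hence $v$ is bounded, harmonic, and $2\pi$-periodic on $\M$. Since $\chi=1+O(z^{n+1})$, we find that
\begin{equation}\label{eq:vprop}
v=-d+o(1)\ \text{ on }\M\qquad\text{and}\qquad v(i\infty)=A^{1/(1-\theta)}-\frac2e.
\end{equation}
Our goal is thus to show that $v\leq0$.

\begin{lemma}\label{lem:compact}
Consider a sequence of extremal functions with $\theta\to0$ and arbitrary $n$, and points $s_0$ on $\partial\M$ with $d(s_0)\to0$. We can pass to a subsequence, make increasing real affine changes of the variable $s$, add imaginary constants to $P$ and $\U$, and add multiples of $2\pi i$ to $\xi$, in such a way that the following holds. We have $W\to W_*$ and $\U\to\U_*$ locally uniformly in $\C$, and $\xi\to i\Phi_*$ locally uniformly in $\UH$. The points $s_0$ converge to a point of $\UH$ with $|\mre s|\leq\pi$.
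\end{lemma}

\begin{proof}
We begin by arranging that $s_0=i$, that $\xi(i)$ converges, and that $P(i)$ is real, keeping the relation $W=P-\U$. By Harnack's inequality, $d\to0$ locally uniformly as a function of $\xi$, so $h$ tends to a nonconstant function of $\xi$. If $\xi'(i)$ were unbounded, then along a subsequence the univalent inverse of $\xi$ would tend to the constant $i$. Since the functions $h$ are uniformly bounded and harmonic, their limit would be constant. Hence $\xi'(i)$ is bounded.

The function $-i(\xi-\beta)$ differs by a real linear function from a function with nonnegative imaginary part. By the Nevanlinna representation, it can be written as $\gamma_0+\gamma_1s+(1+s^2)N(s)$ with $\gamma_0,\gamma_1$ real and $\mim N\geq0$. The bounds on $\xi(i)$ and $\xi'(i)$ show that $\gamma_0$, $\gamma_1$, and $N(i)$ are bounded. So the functions $\xi$ form a normal family. Together with \eqref{eq:mono}, the representation also gives $\mre\xi\leq C'(1+|s|)^4$ in $\UH$, with $C'$ independent of the member of the sequence.

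Next we use that $(1-\theta)P=\cH+W-\psi$. By Lemma~\ref{lem:bounds}, $P(i)$ and $\cH(i)$ are bounded. Since $P$ and $\cH+3$ have nonnegative real part, both are $O((1+|s|^2)/\mim s)$. Hence
\[|W|+|\U|\leq\frac{\exp\big(C''(1+|s|)^4\big)}{|\mim s|}\]
in $\UH$, and by reflection in all of $\C$. Multiplying by $s^2-r^2$ and using the maximum principle in $|s|\leq r$, we can remove the denominator. We may therefore assume that $W$ and $\U$ converge to entire functions of finite order, and that $\xi$ converges in $\UH$. The limit of $\xi$ is nonconstant by \eqref{eq:mono}.

Denote the limits by the same letters, and put $T=\sigma_-(-i\xi)$ near $i$. Since $d\to0$, we have $\mre\U=\mre\U_*\circ T$, and so $\U=\U_*\circ T$ after adding an imaginary constant. By \eqref{eq:ode}, $\U'=-W\xi'$. Comparing with \eqref{eq:model}, we get $W=W_*\circ T$. Thus $\cos T$ and $\sin T$ extend to entire functions of finite order that are real on $\R$. Hence $T$ is a real polynomial. The function $\Phi_*\circ T=-i\xi$ has no poles in $\UH$, so $T$ takes values in $2\pi\Z$ only on $\R$. This forces $T$ to have degree one, and $T$ is increasing because $\mim T(i)>0$. We take $T$, shifted by a multiple of $2\pi$, as the new variable.
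\end{proof}

\begin{lemma}\label{lem:extend}
There is an $\eta>0$ such that the following holds for all sufficiently small $\theta$. Let $s_0$ be a point of $\partial\M$ with $v(s_0)\geq-\eta$, and let $\Sigma$ be the vertical segment from $s_0$ to $\R$.
\begin{enumerate}
\item[(a)] The function $v$ extends to a bounded subharmonic function in a rectangle around $\Sigma$ with base on $\R$ and top in $\M$, and $\limsup v\leq0$ on the base. The extensions belonging to different points $s_0$ agree where they overlap.
\item[(b)] If $v(s_0)=-\eta$, then $v\leq0$ on $\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B=\{|\mre s|\leq3\pi,\ 0<\mim s\leq5\}$. We claim that for a sequence normalized as in Lemma~\ref{lem:compact}, the following statements eventually hold.
\begin{enumerate}
\item[(i)] The top of $B$ lies in $\M$, and $s_0$ lies below it with $|\mre s_0|<2\pi$. We have $|\xi|\leq C$ on the top and at $s_0$.
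\item[(ii)] The function $\Phi$ continues analytically to $B$. It is real on the base, except at three poles near which $\mim\Phi>0$ in $B$.
\item[(iii)] On the lines $\mre s=\pm\pi,\pm3\pi$ in $B$, we have $\mim\Phi\leq-\frac14\mim s$ and $|\Phi|+|\log W|+|\U'|\leq C$.
\item[(iv)] If $s$ is in $B$, $|\mre s-2\pi j|\leq\pi$, and $\Phi(s)$ is real, then $|\Phi(s)+2\pi j|<3$.
\end{enumerate}
Statement (i) holds because $-\mim\Phi_*>3.9$ on the top of $B$. By Hurwitz's theorem, the zeros of $W$ near $\overline B$ consist of two zeros close to each of $0$ and $\pm2\pi$. None of them is in $\UH$, by \eqref{eq:ode}, since $\xi'$ is analytic there while $\theta P'-\U'\to-\U_*'$, which does not vanish at these three points. As $W\geq0$ on $\R$, they are real double zeros. So $\Phi$ continues to $B$ and, by reflection, across the base. By \eqref{eq:Phi}, it has three simple real poles, whose positions and residues tend to those of $\Phi_*$, and its regular part converges uniformly to that of $\Phi_*$. This proves (ii). It also shows that $\mim\Phi/\mim s$ converges uniformly to $\mim\Phi_*/\mim s$ on $\overline B$ away from the poles. The latter function is at most $-1/2$ on the four lines. It vanishes only on the arcs $\sigma_-(\overline{J_*})+2\pi j$, where $|\Phi_*+2\pi j|\leq R<3$. This proves (iii) and (iv).

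By \eqref{eq:d}, \eqref{eq:vprop}, and Lemma~\ref{lem:compact}, an argument by contradiction now gives an $\eta>0$ such that (i)--(iv) hold in a suitable affine coordinate whenever $\theta$ is small and $v(s_0)\geq-\eta$.

On the part of $B$ where $|\mre s-2\pi j|\leq\pi$, we define
\[v\coloneqq A^\kappa\mre\U-\Psi(\Phi+2\pi j).\]
Since $\Psi$ is periodic in the lower half-plane, (iii) shows that these definitions fit together, and they agree with the earlier one on $\M$. By (iv) and Lemma~\ref{lem:super}, $v$ is subharmonic. It is bounded. On the base we have $\mre\U=0$ and, by (ii), $\liminf\Psi(\Phi+2\pi j)\geq0$.

The definition does not depend on the choice of $B$. Indeed, $\Phi$ is obtained by continuing downward from $\M$. At a point where $\mim\Phi\geq0$, the shift $2\pi j$ is determined by (iv) from the value of $\Phi$ at the nearest point at or above it where $\Phi$ is real. This proves (a).

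Now let $v(s_0)=-\eta$, so that $d(s_0)=\eta+o(1)$. By (i) and Harnack's inequality in the coordinate $\xi$, we have $v\leq-c\eta+o(1)$ on the top of $B$. On the vertical sides, (i) and (iii) show that $\log\chi$ is bounded and that $\xi=i\Phi+o(1)$. At points of these sides that lie in $\Omega$, \eqref{eq:v} and the uniform continuity of $\Gamma$ give $v=-d+o(1)\leq o(1)$. At the other points we have $\mim s=o(1)$ by (iii). There $\mre\U=o(1)$ and $\Psi\circ\Phi\geq-o(1)$, so again $v\leq o(1)$.

For $s$ on $\Sigma$, the harmonic measure in $B$ of the top is at least $c\mim s$, and that of the vertical sides is at most $C\mim s$. Hence $v(s)\leq(-c\eta+o(1))\mim s$, which proves (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\theta$ be so small that Lemmas~\ref{lem:bounds} and~\ref{lem:extend} apply. Let $G$ be the closed periodic set of real numbers $t$ such that $v\geq-\eta$ at the point of $\partial\M$ above $t$. Let $D$ be the interior of
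\[\M\cup\{s\in\UH:\mre s\in G\}.\]
By Lemma~\ref{lem:extend}~(a) and periodicity, $v$ is bounded and subharmonic in $D$, and $\limsup v\leq0$ at the real boundary points. Any other finite boundary point lies either on $\partial\M$, with $v\leq-\eta$, or on a segment $\Sigma$ over a point of $\partial G$. In the second case Lemma~\ref{lem:extend}~(b) applies. So $v\leq0$ in $D$ by the maximum principle. By \eqref{eq:vprop}, this gives $A\leq(2/e)^{1-\theta}$, which is \eqref{eq:main}.

It remains to identify $f$. By \eqref{eq:A}, we have $v(i\infty)=0$. Thus $v$, as a harmonic function of $z$, has a maximum at the origin and vanishes identically on $\M$. Put $T=\sigma_-\circ\Phi$. By \eqref{eq:model} and \eqref{eq:Phi}, the function $A^\kappa\U-\U_*\circ T$ is constant and $A^\kappa W=W_*\circ T$. Hence both $e^{iT}$ and $e^{-iT}$ are Laurent polynomials in $z$, and so they are monomials. As $W$ has degree $n$ and mean $A$, and is nonnegative on $\T$, we get $W=A(1+\mre\zeta z^n)$ on $\T$ for some unimodular $\zeta$. The normalized function \eqref{eq:ext} is extremal and has the same $W$. Since $W$ determines $f$ through \eqref{eq:ode} and $\psi-W=O(z)$, the two functions coincide.
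\end{proof}

\section{An application}\label{sec:appl}
Since $p_0$ is independent of $n$, restriction to curves carries Theorem~\ref{thm:main} to the polydisc $\D^d$.

\begin{corollary}
Suppose that $p_0\leq p\leq\infty$ and $d\geq1$. If $f(z)=\sum_\alpha c_\alpha z^\alpha$ is in $H^p(\D^d)$ and has no zeros in $\D^d$, then
\[|c_\alpha|\leq\left(\frac2e\right)^{1-1/p}\|f\|_{H^p(\D^d)}\]
for every multi-index $\alpha\neq0$. The constant is best possible for each $\alpha$.
\end{corollary}

\begin{proof}
The case $p=\infty$ follows by letting $p\to\infty$, so we assume that $p<\infty$. By dilating, we may also assume that $f$ is analytic near the closed polydisc. Choose an integer $K>2|\alpha|$, and put $N_j=K^d+K^{j-1}$ for $1\leq j\leq d$ and $n=\sum_jN_j\alpha_j$. If $\sum_jN_j\gamma_j=n$ for a multi-index $\gamma$, then $|\gamma|\leq2|\alpha|$, and comparing digits in base $K$ gives $\gamma=\alpha$. For $\zeta$ in $\T^d$, the function
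\[g_\zeta(w)=f(\zeta_1w^{N_1},\ldots,\zeta_dw^{N_d})\]
is therefore zero-free with $n$th coefficient $c_\alpha\zeta^\alpha$. Apply Theorem~\ref{thm:main} to $g_\zeta$, and note that the average of $\|g_\zeta\|_p^p$ over $\T^d$ is $\|f\|_{H^p(\D^d)}^p$. Equality is attained by \eqref{eq:ext} with $z^\alpha$ in place of $z^n$.
\end{proof}

\end{document}
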